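# Relative Equilibria of Point Vortices Are Nondegenerate for Generic Strengths

Claude

*Autonomous unpublished manuscript*

## Introduction

Morse theory is one of the main tools in the study of relative equilibria, both of gravitating bodies and of point vortices. Its use requires the critical points to be nondegenerate, and this is usually taken as a hypothesis. In this paper we prove the hypothesis for any number of point vortices in the plane, provided the strengths lie off an algebraic hypersurface.

Vortices of real strengths $e_1,\dots,e_n$ at distinct points $q_i\in\mathbf C$ rotate rigidly about the origin when
$$\lambda\,\overline{q_i}=\sum_{j\ne i}\frac{e_j}{q_i-q_j}\qquad(i=1,\dots,n)$$
for some real $\lambda\neq0$. Equivalently, $q$ is a critical point of $H+\lambda Q$, where
$$H=-\sum_{i<j}e_ie_j\log|q_i-q_j|^2,\qquad Q=\sum e_i|q_i|^2 .$$
This relative equilibrium is *nondegenerate* if the kernel of the Hessian is spanned by the infinitesimal rotation. Our main result (Corollary 2.9) is that **for every $n\ge2$ there is a nonzero polynomial $D_n$ such that all relative equilibria are nondegenerate whenever $D_n(e_1,\dots,e_n)\ne0$.** The strengths may have either sign, and the statement covers the complex solutions as well.

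The question goes back to Smale [15], who asked whether the Newtonian potential is nondegenerate for almost all masses. Palmore [10], [11] used Morse theory to estimate the number of relative equilibria of bodies and of vortices. Roberts [12], [13] developed the theory for vortices and related it to stability. Some restriction on the strengths is needed, since the regular heptagon of equal vortices is degenerate.

The closest earlier results concern the weaker property of finiteness. O'Neil [8] counted the generic configurations which are at rest or translate. For rotating configurations, finiteness theorems were proved for four vortices by Hampton and Moeckel [5] and by O'Neil [9], and for five by Yu and Zhu [17]. For the Newtonian problem see Albouy and Kaloshin [1] and the recent preprint [18], which treats generic masses for all $n$. We know of no earlier proof of generic nondegeneracy for all $n$. We do not settle the Newtonian case.

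Sard's theorem does not apply directly, as there are $2n$ equations and only $n$ parameters. Adding weak vortices to a real configuration, in the manner of Xia [16] or of Barry, Hall and Wayne [3], produces nondegenerate examples. It does not exclude a degenerate family over some other open set of strengths. For that one has to follow every complex solution.

We do so by letting one strength tend to zero. The weak vortex lies on a cycle of a pair of rational maps, the same pair that Khavinson and Neumann [6] use for gravitational lenses. We prove by induction that all such cycles have transcendental multipliers and that all critical points have infinite orbits. The weak vortex need not be negligible in the limit. It can impose a constraint on the other vortices, or pull them apart into two clusters. The induction therefore runs over a class of systems which contains these limits.

Section 1 contains the facts about rational maps. Section 2 contains the induction. Section 3 gives consequences for the number and the stability of real relative equilibria.

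## 1. Background on pairs of rational maps

Let $\Bbbk$ be an algebraically closed field of characteristic zero, and $F$ the field of Puiseux series in $\varepsilon$ over $\Bbbk$. Put $|u|=2^{-\operatorname{ord}u}$. An element is *bounded*, *small* or a *unit* if its order is $\ge0$, $>0$ or $0$. We write $o(1)$ for a small quantity. In Sections 1 and 2 a bar denotes reduction $\mathbf P^1(F)\to\mathbf P^1(\Bbbk)$, whose fibres are the *residue classes*. "Transcendental" means over $\mathbf Q$.

A *pair* $f=(R,S)$ consists of two nonconstant rational functions. We regard it as a self-map of the disjoint union of a $z$-line and a $w$-line, given by $w=R(z)$ and $z=S(w)$. Orbits are forward orbits and include their initial points. A *2-cycle* is a solution of $R(p)=q$, $S(q)=p$. Its *multiplier* is that of $p$ as a fixed point of $S\circ R$.

The next notions are versions of the holes of DeMarco [4] and the rescaling limits of Kiwi [7]. A *cell* of a pair over $F$ is a choice of Möbius coordinates $x,y$ on the two lines in which both maps have nonconstant reductions. We identify cells which differ by Möbius maps with bounded coefficients and unit determinant. Such maps preserve the *spherical norm* $|v|/\max(1,|x|^2)$ of a tangent vector $v$ at $x$.

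A point $u$ over $\Bbbk$ is a *hole* of the cell if $f$ does not send the residue class of $u$ into that of $\bar f(u)$. If $u$ is not a hole, then in local coordinates $f$ is a power series with bounded coefficients which reduces to the Taylor series of $\bar f$. So the class of $u$ contains as many critical points of $f$ as $\bar f$ has at $u$, counted with multiplicity. If there are none, the spherical derivative of $f$ is $1$ throughout the class.

Call $u$ *wandering* if its $\bar f$-orbit is infinite and contains no hole. The $f$-orbit of any point in its class then reduces to the orbit of $u$, and so is infinite. A cell is *good* if all critical points of $\bar f$ are wandering and all 2-cycles of $\bar f$ have transcendental multipliers.

**Setup.** We are given either one good cell, or two good cells: an *outer* cell $(x,y)$ and an *inner* cell $(x/\delta,y/\delta)$, with $\delta$ small. In the second case we require that on the *annuli* $|\delta|<|x|<1$ and $|\delta|<|y|<1$ the maps have the form
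$$x\mapsto\alpha x(1+o(1)),\qquad y\mapsto\beta y(1+o(1)),$$
where $\alpha,\beta$ are units and $\bar\alpha\bar\beta$ is transcendental. Points of the annuli then have infinite orbits which stay in the annuli.

Every other point *belongs* to the outer cell if its coordinate has absolute value $\ge1$, and to the inner cell otherwise. With one cell, every point belongs to it. Measure a tangent vector in the spherical norm of the cell to which its base point belongs. This defines $\|f'(p)\|$ at every periodic point $p$.

At a point belonging to one cell, the norm of that cell is $|\delta|^{-1}$ times the norm of the other. Hence $\|f'(p)\|$ is at least the spherical derivative in the cell of $p$. It is strictly larger if $f(p)$ belongs to the other cell.

**Lemma (1.1)** *In this setup, suppose $\|f'(p)\|>1$ at each periodic point $p$ which reduces to a hole of its own cell. Then every 2-cycle of $f$ has transcendental multiplier.*

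**Proof.** A periodic point cannot reduce to a critical point, since these are wandering. So $\|f'(p)\|\ge1$ at all periodic points. Equality forces $\bar p$ not to be a hole, and $f(p)$ to belong to the same cell as $p$. Thus the multiplier $\rho$ of a 2-cycle either has $|\rho|>1$, or reduces to the multiplier of a 2-cycle of a good cell. In both cases it is transcendental. ∎

The other two lemmas describe the effect of adding a weak pole. For the harmonic version of this perturbation see [14].

**Lemma (1.2)** *Suppose that on the class $|x-c|<1$ of a cell, with $c$ bounded, we have $f(x)=g(x)+\varepsilon/(x-c)$. Assume $g$ is a power series in $x-c$ with bounded coefficients and $g'(c)$ is a unit. Then $f$ has two critical points at which both $x-c$ and $f(x)-g(c)$ have order $1/2$. At any point $p$ of the class, either $f(p)-g(c)$ is small or the spherical derivative exceeds $1$.*

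**Proof.** With $x=c+\sqrt\varepsilon X$, the function $(f-g(c))/\sqrt\varepsilon$ reduces to $\overline{g'(c)}X+1/X$. This gives the first assertion. If $u=\varepsilon/(p-c)$ is not small, then $|f'(p)|=|u^2/\varepsilon|$ and $|f(p)|\le|u|$. The spherical derivative is then at least $|\varepsilon|^{-1}$, and the same holds at $p=c$. ∎

**Lemma (1.3)** *If $\alpha,\beta\in\Bbbk$ and $\alpha\beta$ is transcendental, then for the pair $X\mapsto\alpha X+1/X$, $Y\mapsto\beta Y+1/Y$ all critical orbits are infinite and all 2-cycles have transcendental multipliers.*

**Proof.** After scaling $X$ and $Y$ by reciprocal constants, both maps are $h(X)=\sigma X+1/X$ with $\sigma^2=\alpha\beta$. The five fixed points of $h\circ h$ are $\infty$ and the solutions of $h(X)=\pm X$. Their multipliers are $\sigma^{-2}$ and $(2\sigma\mp1)^2$. The critical points are $\pm\sigma^{-1/2}$. Embed $\mathbf Q(\sigma^{1/2})$ in $\mathbf R$ with $\sigma>1$. The critical orbits are then strictly monotone. ∎

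## 2. Weak vortices and nondegeneracy

As in [1] and [5], we treat positions and their conjugates as independent variables $z_i,w_i$. Write $z_{ij}=z_i-z_j$ and $w_{ij}=w_i-w_j$. For a set $X$ of indices, let $E_X$ be the sum of the $e_i$ over $X$, and $L_X$ the sum of the $e_ie_j$ over unordered pairs in $X$.

A *vortex system* of size $|N|\ge2$ is given by a set $N$ and subsets $A,B$ with at most one element each. Its unknowns are distinct $z_i$ and distinct $w_i$, for $i\in N$, and its equations are
$$w_i=\sum_{j\ne i}\frac{e_j}{z_{ij}}\quad(i\notin B),\qquad z_i=0\quad(i\in B),\tag{$Z_i$}$$
$$z_i=\sum_{j\ne i}\frac{e_j}{w_{ij}}\quad(i\notin A),\qquad w_i=0\quad(i\in A).\tag{$W_i$}$$
The case $A=B=\emptyset$ is the one we want. The pair of a solution is
$$R(z)=\sum_{j}\frac{e_j}{z-z_j},\qquad S(w)=\sum_{j}\frac{e_j}{w-w_j}.$$

A *cluster system* of size $|N|\ge1$ is given by a partition $N=J\sqcup C$, an index $l\in J$, a subset $B\subset N$ with at most one element, and one more parameter $b$. Its unknowns are distinct $z_i$ for $i\in N$, and distinct nonzero $w_i$ for $i\in J$. We set $w_i=0$ for $i\in C$. The equations are $(Z_i)$ for $i\in N$, together with
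$$z_i=\sum_{j\in J\setminus i}\frac{e_j}{w_{ij}}+\frac b{w_i}\qquad(i\in J\setminus l).\tag{$W_i'$}$$
Here $R$ is as before, and $S(w)=b/w+\sum_{j\in J}e_j/(w-w_j)$.

For either kind of system, the equations $(Z_i)$ give
$$\sum_{i<j}e_ie_j\frac{\xi_i-\xi_j}{z_{ij}}=\sum_ie_iw_i\xi_i\qquad\text{whenever }\xi_i=0\text{ for }i\in B.\tag{1}$$
Taking $\xi=z$ gives $\sum e_iz_iw_i=L_N$. In a cluster system, multiply $(W_i')$ by $e_iw_i$, add, and compare. We obtain
$$z_l=\sum_{j\in J\setminus l}\frac{e_j}{w_{lj}}+\frac b{w_l}-\frac t{e_lw_l},\qquad t=L_J+bE_J-L_N.\tag{$W_l'$}$$
This equation lies in the ideal of the others, so adding it does not change the linearized system.

Both kinds of system are invariant under the *scaling* $(z,w)\mapsto(sz,w/s)$. Call the origin of the $z$-line *free* if $B=\emptyset$. Call the origin of the $w$-line *free* if the system is a vortex system with $A=\emptyset$. An origin which is not free is a pole, so it forms a 2-cycle with $\infty$.

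We say that a system is *regular* if, for algebraically independent parameters, every solution has the following properties.

(a) The kernel of the linearized system is spanned by the scaling vector $(z,-w)$.

(b) Every 2-cycle of $(R,S)$ has transcendental multiplier.

(c) Every critical point has an infinite orbit containing neither origin. Every free origin has an infinite orbit not containing the other origin.

In particular, in a regular vortex system with $A=\emptyset$ no $w_i$ is zero.

It is enough to check these properties for solutions algebraic over the field of the parameters. For then (a) shows that the solution variety is a finite union of scaling orbits. So we may name one parameter $\varepsilon$, let $\Bbbk$ be the algebraic closure of the field generated by the others, and assume that the solution lies in $F$.

The derivations $\partial/\partial e_j$ of $\Bbbk$ act on $F$ coefficientwise and do not lower orders. For $\theta=\varepsilon\,d/d\varepsilon$, the quotient $\theta u/u$ reduces to $\operatorname{ord}u$.

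To prove (a) we will rescale the unknowns and equations so that they have reductions. The rank of the Jacobian matrix can only drop under reduction, so it suffices that the reduced system have a one-dimensional kernel. To prove (c) we will lift the critical points of the cells, and locate the remaining ones until all $2\deg-2$ are found for each map.

We begin with the smallest systems.

**Lemma (2.1)** *Vortex systems of size 2 and cluster systems of size 1 are regular.*

**Proof.** Let $N=\{1,2\}$. If $1\notin B$ then $w_1=e_2/z_{12}\ne0$, so $1\notin A$. By symmetry, solutions exist only if $A=B$. For $A=B=\{1\}$ the system reduces to $z_2w_2=e_1$, and for $A=B=\emptyset$ it reduces to $z_{12}w_{12}=e_1+e_2$. This proves (a). By scaling, and by multiplying the $e_i$ and $w_i$ by a common factor, we can make $R=S$ depend on one transcendental $\tau$.

For $A=B=\{1\}$ we get $R=1/z+\tau/(z-1)$. Its three fixed points satisfy $\tau=(z-1)^2(z+1)/z$, so they are transcendental, and $R'=-(z^2+z+1)/z^2$ there. The other two fixed points of $R\circ R$ are $0$ and $\infty$, with multiplier $1+\tau$.

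For $A=B=\emptyset$ we get $R=(1-\tau)/u+\tau/(u+1)$, where $u=z-\tau$. Its fixed points satisfy $\tau=(1-u)(1+u)^2/(u^2+u+1)$. After this substitution $R'$ is a rational function of $u$ with values $-1$ at $u=1$ and $-3$ at $u=-1$, so it is nonconstant. The other two fixed points of $R\circ R$ are the roots of $u^2+u+1$, with multiplier $1-3\tau+3\tau^2$. This proves (b).

Now take $\varepsilon=\tau$. Put $z=1+\sqrt\tau X$ in the first case and $z=-1+\sqrt\tau X$ in the second. The reduction is $-X+1/X$, with critical points $\pm\sqrt{-1}$. On the line $X=s\sqrt{-1}$ it is $s\mapsto-(s+1/s)$, so the critical orbits are infinite and stay near $z=\pm1$. In the second case $R(R(\tau X))=\tau(X-1+o(1))$ for bounded $X$ with $\bar X\ne1$, while $R(\tau X)$ has order $-1$. So the orbit of $0$ is infinite and never returns to $0$. This proves (c).

A cluster system of size 1 has solutions only if $B=\{l\}$, and (a) is clear. Scale so that $w_l=1$. In the coordinate $X=1/w$, the map $R\circ S$ is $X\mapsto\mu X+X/(1-X)$, with $\mu=b/e_l$. Its multipliers are $\mu+1$, $1/\mu$ and $\mu+(1-\mu)^2$. Its critical points satisfy $(1-X)^2=-1/\mu$. For $\varepsilon=1/\mu$ their $m$-th images have order $-m$. Neither origin is free, so (c) follows. ∎

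The next observation will tell us when a solution has a limit.

**Lemma (2.2)** *Let $M$ be a set of at least two indices. Suppose $\operatorname{ord}z_{ij}+\operatorname{ord}w_{ij}=0$ and $z_iw_i$ is bounded for all $i\neq j$ in $M$. Then, after a scaling, all these $z_{ij},w_{ij}$ are units and all these $z_i,w_i$ are bounded.*

**Proof.** In a triangle the least order of the $z_{ij}$ occurs twice. So does the least order of the $w_{ij}$, which is minus the greatest order of the $z_{ij}$. Hence all the $z_{ij}$ have the same order, and we scale it to $0$. Some $w_i$ is then not small, so $z_i$ is bounded, and with it every $z_j$. The same argument applies to the $w_j$. ∎

**Proposition (2.3)** *If all vortex systems of size at most $m$ are regular, so are all cluster systems of size at most $m$.*

**Proof.** We use induction on the size, which we may assume is at least 2. Choose $\varepsilon$ as follows:

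- If $|C|\ge2$, let $\varepsilon=e_a$ for some $a\in C\setminus B$.
- If $C=\{c\}$, let $\varepsilon=b-e_c$.
- If $C=\emptyset$, let $\varepsilon=b$.

Scale so that $w_l=1$. For a derivation $\partial$, apply (1) with $\xi=\partial z$, and add the equations $(W_i')$ multiplied by $e_i\,\partial w_i$. Since $\sum e_iz_iw_i=L_N$, we get
$$\sum_{i<j\in N}e_ie_j\frac{\partial z_{ij}}{z_{ij}}+\sum_{i<j\in J}e_ie_j\frac{\partial w_{ij}}{w_{ij}}+b\sum_{i\in J}e_i\frac{\partial w_i}{w_i}=\partial L_N-\sum_{i\in J}(\partial e_i)z_iw_i.$$
With $\partial=\partial/\partial e_j$ this shows that $z_jw_j$ is bounded for $j\in J$. With $\partial=\theta$ it gives
$$\sum_{i<j\in N}\bar e_i\bar e_j\operatorname{ord}z_{ij}+\sum_{i<j\in J}e_ie_j\operatorname{ord}w_{ij}+\bar b\sum_{i\in J}e_i\operatorname{ord}w_i=0.\tag{2}$$
The orders are rational, so we may compare coefficients of monomials in the remaining parameters.

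*The case $|C|\ge2$.* By (2), the $w_i$ with $i\in J$ are units. So are the $z_{cj}$ with $c\in C\setminus a$ and $j\ne a,c$. For $i,j\in J$ the orders of $z_{ij}$ and $w_{ij}$ are therefore nonnegative, and by (2) their sum is zero. Thus these are units too, and $z_j$ is bounded for $j\ne a$.

Write $R=R_0+\varepsilon/(z-z_a)$. Equation $(Z_a)$ says $R_0(z_a)=0$. Since $R_0(z)=E_{N\setminus a}z^{-1}(1+o(1))$ for unbounded $z$, the point $\bar z_a$ is a finite zero of $\bar R_0$. The other unknowns reduce to a solution of the cluster system with $a$ deleted. In that system $\bar z_a$ maps to the periodic point $w=0$, so by (c) it is not critical. The reduced Jacobian matrix is block triangular, with last block $\bar R_0'(\bar z_a)\neq0$. This proves (a).

The cell $(z,w)$ has the single hole $\bar z_a$, whose orbit is finite. So the cell is good, and a free origin is wandering. Also $\bar z_a\ne0$, since an origin with finite orbit is a pole.

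The map $f$ interchanges the classes of $w=0$ and $z=\infty$, and $R(S(w))=(E_{N\setminus a}/b)\,w(1+o(1))$ for small $w$. Lemma 1.2 gives the two remaining critical points of $R$. Their values are small and nonzero, so their orbits are infinite and miss both origins. This proves (c). A periodic point in the class of $\bar z_a$ cannot have a small image, as its orbit would never return. Lemmas 1.2 and 1.1 now give (b).

*The case $C=\{c\}$.* By (2), Lemma 2.2 applies to $N$. Since $t=\varepsilon E_J$, the equations, including $(W_l')$, reduce to the vortex system $(N,\{c\},B)$. The cell $(z,w)$ has no holes, so (a), (b) and (c) are inherited from the reduction.

*The case $C=\emptyset$.* By (2), Lemma 2.2 applies to $J$, and we rescale accordingly. The equations $(W'_i)$ read
$$z_i=\sum_{j\ne i}\frac{e_j}{w_{ij}}+\frac{\varepsilon c_i}{w_i},$$
where $c_i=1$ for $i\ne l$ and $c_l=1-E_J/e_l\ne0$.

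Suppose first that all $w_i$ are units. The system reduces to the vortex system $(J,\emptyset,B)$, which gives (a). The only hole of the cell $(z,w)$ is $w=0$. By (c) for the reduction, this point is not critical. For the same reason the critical points, the point $\bar S(0)$, and the origin $z=0$ if free, are all wandering.

Lemma 1.2 gives the two remaining critical points of $S$. Their values reduce to $\bar S(0)$, whose orbit contains neither origin. This proves (c). A periodic point cannot map into the class of $\bar S(0)$, so Lemmas 1.2 and 1.1 give (b).

Suppose instead that some $w_i$ is small. Its equation shows that $\varepsilon/w_i$ is bounded. If $\varepsilon/w_i$ were small, the reduction would solve $(J,\emptyset,B)$ with $\bar w_i=0$, which is impossible. So $w_i=\varepsilon\eta$ with $\eta$ a unit. With $\eta$ as unknown, the system reduces to $(J,\{i\},B)$ together with one equation determining $\eta$. This proves (a).

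Take $x=1/z$, $y=w$ and $\delta=\varepsilon$. The outer cell has only the periodic hole $w=0$, so it is good. On the annuli we can take $\alpha=E_J$ and $\beta=1/e_i$. In the inner coordinates $X,Y$, the map $S$ is
$$\frac1X=\frac\varepsilon Y+\frac{e_i}{Y-\eta}+O(\varepsilon)\qquad(Y\text{ bounded}).$$
So the inner reduction is $X\mapsto E_JX$, $Y\mapsto(Y-\bar\eta)/e_i$, and this cell is good too. Its only finite hole is $Y=0$, whose image is wandering. Lemma 1.2 applies at this hole, in the coordinates $Y$ and $1/X$. It gives the two remaining critical points, and (c) and (b) follow as before. ∎

For the rest of the induction, fix a vortex system of size $n\ge3$, and **assume that all smaller vortex systems are regular**. By Proposition 2.3 the smaller cluster systems are regular too. Choose $a\notin A\cup B$, and put $\varepsilon=e_a$ and $M=N\setminus a$. Write
$$R=R_0+\frac\varepsilon{z-z_a},\qquad S=S_0+\frac\varepsilon{w-w_a}.$$
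The equations $(Z_a)$ and $(W_a)$ say that $(z_a,w_a)$ is a 2-cycle of $(R_0,S_0)$. Let $u[h]$ denote the coefficient of $\varepsilon^h$ in $u$.

**Lemma (2.4)** *The elements $\varepsilon z_aw_a$ and $z_jw_j$, for $j\in M$, are bounded. For each $h\in\mathbf Q$, summing over pairs in $M$,*
$$\sum_{\operatorname{ord}z_{ij}=h}e_ie_j-\sum_{\operatorname{ord}w_{ij}=-h}e_ie_j=t_h-t_{h-1},\qquad t_h=z_a[h]\,w_a[-h-1].\tag{3}$$
*Moreover $t_h=0$ unless $\varepsilon z_aw_a$ is a unit and $h=\operatorname{ord}z_a$.*

**Proof.** By (1) and its counterpart for $w$,
$$\sum_{i<j}e_ie_j\frac{\partial(z_{ij}w_{ij})}{z_{ij}w_{ij}}=\partial L_N-\sum_i(\partial e_i)z_iw_i.$$
Taking $\partial=\theta$ and $\partial=\partial/\partial e_j$ proves the first assertion, and the last one follows from it.

Now use (1) with $\xi_i=z_i[h]\varepsilon^h$. The quotient $(\xi_i-\xi_j)/z_{ij}$ reduces to $1$ if $\operatorname{ord}z_{ij}=h$, and to $0$ otherwise. Comparing constant terms, the first sum in (3) equals $\sum_{i\in M}e_iz_i[h]w_i[-h]+t_h$. In the same way, the second equals $\sum_{i\in M}e_iz_i[h]w_i[-h]+t_{h-1}$. ∎

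This leaves two possibilities. In the first, the vortices of $M$ stay together.

**Proposition (2.5)** *If $\varepsilon z_aw_a$ is small, the solution satisfies* (a), (b) *and* (c).

**Proof.** The $e_ie_j$ are linearly independent over $\mathbf Q$, so (3) gives $\operatorname{ord}z_{ij}=-\operatorname{ord}w_{ij}$ on $M$. Rescale as in Lemma 2.2. Then $(R_0,S_0)$ has no holes in the cell $(z,w)$, and $(\bar z_a,\bar w_a)$ is a 2-cycle of its reduction.

*Suppose $\bar z_a$ and $\bar w_a$ are both finite.* Then neither is a pole. The equations for $M$ reduce to the vortex system $(M,A,B)$. Put $\alpha=R_0'(z_a)$ and $\beta=S_0'(w_a)$. By induction $\bar\alpha\bar\beta$ is transcendental. The reduced Jacobian matrix is block triangular, and the block of $a$ has determinant $\pm(\bar\alpha\bar\beta-1)\ne0$. This proves (a).

Take $x=z-z_a$, $y=w-w_a$ and $\delta=\sqrt\varepsilon$. For small $x$ and $y$ the maps are
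$$x\mapsto\alpha x+O(x^2)+\varepsilon/x,\qquad y\mapsto\beta y+O(y^2)+\varepsilon/y.$$
The holes of the outer cell are the periodic points $x=0$ and $y=0$, so it is good. The inner reduction is the pair of Lemma 1.3, and it has no finite holes. Lemma 1.1 gives (b).

The two cells account for $(2n-4)+2$ critical points of each map, which is all of them. The inner critical orbits stay in the classes of $\bar z_a$ and $\bar w_a$. These points are not origins, because a periodic origin of the reduction is a pole. The rest of (c) is inherited from the outer cell.

*Otherwise we may assume, by symmetry, that $\bar z_a=\infty$.* Then $\bar w_a=0$ is a pole of $\bar S_0$, so $\bar w_i=0$ for some $i\in M$. The equations of $a$ give
$$w_a=\frac{E_M}{z_a}(1+o(1)),\qquad w_a-w_i=\frac{e_i}{z_a}(1+o(1)).$$
As $E_M\ne e_i$, we have $w_i\ne0$, and hence $A=\emptyset$.

By $(W_i)$, the element $\zeta=\varepsilon z_a$ is bounded. If it were small, the reduction would solve $(M,\emptyset,B)$ with $\bar w_i=0$. So $\zeta$ is a unit, and so is $\eta=(w_a-w_i)/\varepsilon$. Use $\zeta,\eta$ as unknowns in place of $z_a,w_a$. Then $(Z_a)$, $\varepsilon(W_a)$ and $(W_i)$ reduce to
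$$w_i=0,\qquad\zeta=\frac{e_i}\eta,\qquad z_i=\sum_{j\in M\setminus i}\frac{e_j}{w_{ij}}-\frac1\eta .$$
The reduced system is therefore $(M,\{i\},B)$ together with two equations determining $\eta$ and $\zeta$. This proves (a).

Take $x=1/z-1/z_a$ and $y=w-w_a$, and let $\delta^2=-\varepsilon/z_a^2$, so that $\operatorname{ord}\delta=3/2$. The outer cell again has only the periodic holes $x=0$ and $y=0$. For small $x,y$ we have
$$R_0=w_a+\alpha x+O(x^2),\qquad T:=1/S_0=1/z_a+\beta y+O(y^2),$$
with $\bar\alpha=E_M$ and $\bar\beta=1/e_i$. The maps are
$$x\mapsto\alpha x+O(x^2)-\frac\varepsilon{z_a}+\frac{\delta^2}x,\qquad y\mapsto\beta y+O(y^2)-\frac{\varepsilon T^2}{y+\varepsilon T}.$$
Here $\varepsilon/z_a$ has order $2$, and $|T|\le\max(|\varepsilon|,|y|)$. So the linear terms dominate on the annuli. For $|y|\le|\delta|$ we have $-\varepsilon T^2=\delta^2(1+o(1))$. Thus the inner reduction is again the pair of Lemma 1.3, with no finite holes. This gives (b) and accounts for all critical points.

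The origin $w=0$ is free, and at this point $y$ has order $1$. So it lies in an annulus. Its orbit is infinite and misses $z=0$, and no orbit which stays in one of the cells contains it. The inner critical orbits also miss $z=0$. The rest of (c) is inherited from the outer cell. ∎

In the second possibility, $\varepsilon z_aw_a$ is a unit. We scale so that $\operatorname{ord}z_a=\operatorname{ord}w_a=-1/2$. The next lemma shows that the other vortices then form two clusters, which may overlap.

**Lemma (2.6)** *There is a partition $M=I\sqcup C\sqcup J$ with the following properties.*

(i) *For $i\in I$, the $z_i$ and their differences have order $-1/2$. The same holds for the $w_j$ with $j\in J$.*

(ii) *For $i\in J\cup C$, the $z_i$ have order $\ge1/2$ and their differences have order $1/2$. The same holds for the $w_i$ with $i\in I\cup C$.*

(iii) *There are $k\in I$ and $l\in J$ with $\operatorname{ord}(z_a-z_k)=\operatorname{ord}(w_a-w_l)=1/2$.*

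**Proof.** By (3), for $h\ne\pm1/2$ we have $\operatorname{ord}z_{ij}=h$ if and only if $\operatorname{ord}w_{ij}=-h$. So if one of these two orders is $\pm1/2$, so is the other. Since $t_{-1/2}\neq0$, this happens for some pair in $M$.

Suppose $\operatorname{ord}z_{ij}=h>1/2$. For any other $m\in M$, one of $w_{im},w_{jm}$ has order $\le-h$, so the corresponding difference of the $z$'s has order $\ge h$. Then all differences of the $z$'s in $M$ have order $\ge h$, a contradiction. By symmetry, all the $z_{ij}$ and $w_{ij}$ have orders in $[-1/2,1/2]$.

If some $z_i$ had order $<-1/2$, all would. As the $z_jw_j$ are bounded, all $w_j$ would then have order $>1/2$, which is impossible. So all $z_i$ have order $\ge-1/2$, and likewise all $w_i$.

Let $I$ be the set where $\operatorname{ord}z_i=-1/2$, let $J$ be the set where $\operatorname{ord}w_i=-1/2$, and let $C$ be the rest of $M$. We have $\operatorname{ord}w_i\ge1/2$ on $I$ and $\operatorname{ord}z_i\ge1/2$ on $J$, so $I$ and $J$ are disjoint. Since $w_a=R_0(z_a)$ has order $-1/2$, some $k$ has $\operatorname{ord}(z_a-z_k)\ge1/2$, and then $k\in I$. We find $l\in J$ in the same way.

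For $c\in C$, the order of $z_{ck}$ is $-1/2$, so that of $w_{ck}$ is $\pm1/2$. It is not $-1/2$, and therefore $\operatorname{ord}w_c\ge1/2$. Similarly $\operatorname{ord}z_c\ge1/2$. This proves (ii).

Fix $i\in I$, and let $D$ be the set of $m\in N$ with $\operatorname{ord}(z_m-z_i)\ge1/2$. It does not meet $B$. Apply (1) with $\xi_m=z_m-z_i$ on $D$ and $\xi_m=0$ elsewhere. The right side is small, and the left side reduces to $L_{D\setminus a}$. Hence $D\setminus a=\{i\}$. With its counterpart for $J$, this proves (i). Now $w_a=e_k/(z_a-z_k)+o(1)$, and similarly for $z_a$, which gives (iii). ∎

**Proposition (2.7)** *If $\varepsilon z_aw_a$ is a unit, the solution satisfies* (a), (b) *and* (c).

**Proof.** Let $r=\sqrt\varepsilon$, and take as unknowns
$$Z_i=z_i/r\ \ (i\in J\cup C),\qquad W_i=rw_i\ \ (i\in J),\qquad v=(w_a-w_l)/r,$$
$$\tilde W_i=w_i/r\ \ (i\in I\cup C),\qquad\tilde Z_i=rz_i\ \ (i\in I),\qquad u=(z_a-z_k)/r.$$
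Multiply $(Z_i)$ by $r$ for $i\in J\cup C$, and divide $(W_i)$ by $r$ for $i\in J\setminus l$. (An equation $z_i=0$ becomes $Z_i=0$.) These equations reduce to the cluster system $(J,C,l,B)$ in $Z,W$, with $b=E_I+E_C$. Its parameters are algebraically independent because $I\neq\emptyset$. Likewise $\tilde W,\tilde Z$ satisfy the cluster system $(I,C,k,A)$ with the two lines interchanged and $b=E_J+E_C$.

The equations $(Z_a)$, $(W_a)$ and $(W_l)$ reduce to
$$W_l=\frac{e_k}u,\qquad\tilde Z_k=\frac{e_l}v,\qquad Z_l=\sum_{j\in J\setminus l}\frac{e_j}{W_l-W_j}+\frac{E_I+E_C}{W_l}-\frac1v .$$
Comparison with $(W_l')$ gives $\tilde Z_kW_l=t$, a constant. A vector in the kernel of the reduced system restricts to a multiple of the scaling vector on each cluster. The relation $\tilde Z_kW_l=t$ determines one multiple from the other, and then the components in $u$ and $v$ are determined. This proves (a).

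Take $x=rz$, $y=r/w$ and $\delta=\varepsilon$. The annuli are $|r|<|z|,|w|<|r|^{-1}$, and on them
$$R=\frac{E_J+E_C}z(1+o(1)),\qquad S=\frac{E_I+E_C}w(1+o(1)).$$
So $\alpha\beta=(E_I+E_C)/(E_J+E_C)$, which is transcendental.

The outer and inner reductions are the pairs of the clusters $I\cup C$ and $J\cup C$ respectively. Apart from the periodic points facing the annuli, the only holes are the class of $z_k$ in the outer cell and the class of $w_l$ in the inner one. These are poles of the reductions, and have finite orbits. So both cells are good.

The cells account for $2|I|+2(|J|+|C|)-2=2n-4$ critical points of $R$. To find the other two, put $\gamma=-e_k/u^2$. For a unit $X$,
$$R(z_a+\varepsilon X)=w_a+\gamma X+1/X+o(1).$$
Call the point $z_a+\varepsilon X$ *exceptional* if $\gamma X^2=1+o(1)$. Two critical points are exceptional. If $w$ is the image of an exceptional point, then $w-w_a$ and $w-w_l$ are units. Hence $S(w)=e_l/(w-w_l)+o(1)$ is a unit, and lies in an annulus. Thus exceptional points have infinite orbits missing both origins. The same holds for $S$, and the rest of (c) is inherited from the two cells.

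For (b), let $p$ be a periodic point in the outer class of $z_k$. At $p$ put $U=e_k/(x-rz_k)$ and $V=\varepsilon/(x-rz_a)$. Then $|U|>1$, and the coordinate $\tilde W=R/r$ of the image satisfies
$$\tilde W=U+V+O(1),\qquad\frac{d\tilde W}{dx}=-\frac{U^2}{e_k}-\frac{V^2}\varepsilon+O(1).$$
(The point $p$ is not a pole, since poles map to $\infty$ and then to $0$.) The two main terms of the derivative cancel to leading order only at exceptional points, and these are not periodic.

So $|d\tilde W/dx|\ge\max(|U|,|V|)^2>1$. The spherical derivative is therefore at least $1$, and it exceeds $1$ if $\tilde W$ is bounded. If $\tilde W$ is unbounded, then $f(p)$ belongs to the inner cell. Either way $\|f'(p)\|>1$. The class of $w_l$ is treated symmetrically, and Lemma 1.1 applies. ∎

The induction is now complete.

**Theorem (2.8)** *Every vortex system is regular.*

**Proof.** Size 2 is Lemma 2.1. The inductive step is Lemma 2.4 together with Propositions 2.5 and 2.7. ∎

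**Corollary (2.9)** *For each $n\ge2$ there is a nonzero polynomial $D_n\in\mathbf Z[e_1,\dots,e_n]$ with the following property. If $D_n(e)\ne0$, then the Jacobian matrix of the system*
$$w_i=\sum_{j\ne i}\frac{e_j}{z_i-z_j},\qquad z_i=\sum_{j\ne i}\frac{e_j}{w_i-w_j}\qquad(i=1,\dots,n)$$
*has rank $2n-1$ at every complex solution. If moreover $e$ is real, every relative equilibrium with strengths $e$ is nondegenerate.*

**Proof.** By Chevalley's theorem, the set of $e\in\mathbf C^n$ admitting a solution of smaller rank is constructible over $\mathbf Q$. By Theorem 2.8 it contains no point with algebraically independent coordinates. So it lies in a hypersurface $D_n=0$ defined over $\mathbf Q$. We include $\prod e_i$, $E_N$ and $L_N$ as factors of $D_n$. The last two exclude configurations which translate or are at rest.

A relative equilibrium $q$ gives the solution $z=q$, $w=\lambda\overline q$, where the bar now denotes complex conjugation. Up to nonzero factors in its rows and columns, the Jacobian matrix at this solution is the complexified Hessian of $H+\lambda Q$. The scaling vector corresponds to the infinitesimal rotation. ∎

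## 3. Applications and an example

Suppose now that the strengths are positive. Let $\mathcal S$ be the space of configurations without collisions satisfying $\sum e_iq_i=0$ and $Q=1$, modulo rotation. The function $H$ is proper and bounded below on $\mathcal S$, and its critical points are the classes of relative equilibria.

At such a point, the Hessian of $H+\lambda Q$ is nondegenerate on the translations and the dilation. These directions are orthogonal, for the Hessian, to the tangent space of the two constraints. So Corollary 2.9 says that $H$ is a Morse function on $\mathcal S$. Palmore's counting argument [10] then applies without further hypothesis.

**Corollary (3.1)** *For positive strengths with $D_n(e)\neq0$, there are finitely many classes of relative equilibria, and at least $(3n-4)(n-1)!/2$ of them.*

**Proof.** Minimizing $H$ over the collinear configurations with a given order produces $n!/2$ classes. We check that each has index $n-2$.

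Let $x_1<\dots<x_n$ be one of them, scaled so that $\lambda=1$. The Hessian is positive definite along the line. Across the line it is a positive multiple of $1-\Lambda$, where $(\Lambda y)_i=\sum_{j\neq i}e_jy_{ij}/x_{ij}^2$. The operator $\Lambda$ is self-adjoint for the weights $e_i$. It kills constants and fixes $x$.

Let $y$ be an eigenvector which is not an affine function of $x$, with eigenvalue $\mu$. Choose its sign so that $m=\max y_{ij}/x_{ij}$ is positive. Then $y'=y-mx$ is nonincreasing and nonconstant, and $y'_i=y'_{i+1}$ for some $i$. Subtracting the $i$-th entry of $\Lambda y'=\mu y-mx$ from the next one gives
$$(\mu-1)\,m\,(x_{i+1}-x_i)=\sum_{j\ne i,i+1}e_j(y_i'-y_j')\bigl(x_{i+1,j}^{-2}-x_{ij}^{-2}\bigr)>0 .$$
So $\mu>1$, and the index is $n-2$.

By [2], the Poincaré polynomial of $\mathcal S$ is $\prod_{j=2}^{n-1}(1+jt)$. Its coefficients add up to $n!/2$, and that of $t^{n-2}$ is $(n-1)!$. The Morse inequalities give at least $n!/2+2\bigl(n!/2-(n-1)!\bigr)$ critical points. Finiteness holds because the solutions in Corollary 2.9 form an algebraic curve, which is a finite union of scaling orbits. ∎

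The second application is to stability. Roberts [12] proved that, for positive strengths, a relative equilibrium is linearly stable if and only if it is a nondegenerate local minimum of $H$ on $\mathcal S$. He also showed that it is then nonlinearly stable modulo the symmetries.

**Corollary (3.2)** *For positive strengths with $D_n(e)\ne0$, the linearly stable relative equilibria are exactly the local minima of $H$ on $\mathcal S$. In particular, there is at least one.*

**Proof.** Combine Roberts's theorem with Corollary 2.9, and note that $H$ attains its minimum. ∎

We end with an example showing that the constrained systems do occur. In Proposition 2.5 the reduced system is nondegenerate, so each of its solutions has at most one lift up to scaling. We use this to count solutions with $A=B=\emptyset$.

For $n=2$ there is one solution. Its map $S\circ R$ has five fixed points, which give the three collinear and two equilateral solutions for $n=3$. For each of these, $S\circ R$ has ten fixed points, giving at most 50 solutions for $n=4$.

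Each of the six systems of size 3 with exactly one constraint has a single solution, and these contribute at most six more. The situation of Lemma 2.6 does not arise for $n\le4$, because one of the required cluster systems has no solution. The total is 56, which is O'Neil's bound for four vortices [9].
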